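# Homotopy invariance for the homology of Chevalley groups: the sharp range

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a simply connected Chevalley group with irreducible root system of rank $r$, and let $R$ be a regular ring containing an infinite field. We prove that $H_j(G(R),\mathbb Z)\to H_j(G(R[t]),\mathbb Z)$ is an isomorphism for all $j<r$, whatever the dimension of $R$. In degree $r$ the cokernel has infinite rank whenever $R$ is a domain that is not a field. This answers a question of Knudson, and extends the $K_1$- and $K_2$-analogues of the Bass–Quillen conjecture over infinite fields to all higher degrees. We also prove that $H_r(G(\mathbb Z[t]),\mathbb Q)$ is infinite-dimensional.

## 1. Introduction

Throughout, $G$ is a simply connected Chevalley–Demazure group scheme with irreducible root system $\Phi$ of rank $r$, and $E(R)\subset G(R)$ is the elementary subgroup. Rings are commutative, and homology has integer coefficients unless stated otherwise.

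Quillen's theorem $K_*(R[t])=K_*(R)$ for regular $R$ concerns the stable linear group. Knudson [Kn2] proved an unstable version for $E_2$ over domains with many units. He asked whether the functors $H_j(E_n(-))$, $n>2$, are homotopy invariant on smooth affine schemes over an infinite field. The best previous results that I know are these.

* **One variable over a field.** For an infinite field $k$, $H_*(G(k[t]))=H_*(G(k))$. This is due to Knudson [Kn1] and Wendt [W2], following Soulé [So].
* **Degree 1.** If $r\ge2$ and $R$ is regular and contains a field, then $G(R[t])=G(R)E(R[t])$. This is work of Suslin, Vorst, Abe and Stavrova; see [Sta, Theorem 1.3].
* **Degree 2.** For the same rings, $K_2(\Phi,R[t])=K_2(\Phi,R)$ if $\Phi$ is simply laced, contains $A_4$ and is not $E_8$. This is work of Tulenbaev [Tu], Lavrenov–Sinchuk–Voronetsky [LSV1] and Sinchuk [Si]. It is expected in [LSV1] for all $r\ge3$.
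* **Degrees $\ge3$.** For classical groups one can use homological stability [vdK], but the required rank grows with $\dim R$.
* **Failure.** Invariance fails for $H_1$ in rank 1 [KM] and for $H_2$ in rank 2 [W1]. The space $H_{n-1}(SL_n(\mathbb Z[t]),\mathbb Q)$ is infinite-dimensional for $n=2$ [GMV] and $n=3$ [CK]. For general $n$, $SL_n(\mathbb Z[t])$ is not of type $FP_{n-1}$ [BMW].

We show that invariance holds below the rank and first fails exactly at the rank.

**Theorem A.** *Let $R$ be a regular ring containing an infinite field, or a smooth algebra over a valuation ring with infinite residue field. Then*
$$H_j(G(R))\longrightarrow H_j(G(R[t_1,\dots,t_n]))$$
*is an isomorphism for all $j<r$ and all $n$. The same holds for $GL_{r+1}$. For rings of the first kind it also holds for $E$.*

**Theorem B.** *Let $R$ be a domain having a nonzero prime ideal with infinite residue field, or let $R=\mathbb Z$. Then the kernel of the split surjection $H_r(G(R[t]))\to H_r(G(R))$ maps onto a free abelian group of infinite rank. If moreover $r\ge 2$ and $R$ is regular and contains a field, the same holds for $E$.*

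So for $n\ge3$ the answer to Knudson's question is yes for $j\le n-2$. It is no for $j=n-1$, on every smooth affine variety of positive dimension.

For $r\ge3$ and $R$ an algebra over an infinite field, $H_2(E(R))=K_2(\Phi,R)$ by [Ste] and [LSV2]. Theorem A therefore confirms the expectation of [LSV1] over infinite fields. It also identifies the higher unstable $K$-groups.

**Corollary C.** *Let $r\ge2$ and let $R$ be smooth over an infinite field. There is a natural map*
$$\pi_j\big(BE(R)^+\big)\longrightarrow[S^{j-1}\wedge(\operatorname{Spec}R)_+,\,G]_{\mathbb A^1,*}$$
*which is bijective for $2\le j<r$ and surjective for $j=r$.*

Theorem A does not extend to all finite fields. Evaluation at $0$ and $1$ maps $Sp_4(\mathbb F_2[t])$ onto $S_6\times S_6$, so $H_1(Sp_4(\mathbb F_2[t]))\ne H_1(Sp_4(\mathbb F_2))=\mathbb Z/2$.

**Outline.** Put $N(A)=\ker(G(A[t])\to G(A))$, the map being $t\mapsto0$. We show that for $0<j<r$, every class in $H_j(N(R))$ is killed by some substitution $t\mapsto t^m$.

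In §2 we attach to each ring a version of the Bruhat–Tits building, and call a class *tame* if it is carried by this complex. Over a semilocal ring, tame classes of degree $<r$ can be moved into general position (§3). It follows that the scaling $t\mapsto at$ acts on them polynomially in $a$ (§4). Polynomiality gives both semilocal vanishing and a local–global principle (§5). Over a polynomial ring, every class is tame after a generic change of variables (§6). A simplicial resolution then handles smooth algebras (§7). Theorem B is proved in §8.

## 2. Buildings over rings

If a group $\Gamma$ acts on a space $Y$, let $H^\Gamma_*(Y)$ be the homology of the Borel construction. It maps to $H_*(\Gamma)$, isomorphically if $Y$ is contractible. A class in $H_*(\Gamma)$ *lifts to $Y$* if it lies in the image.

### Substitutions

For $a\in A$ and $m\ge1$, write $[a]$ and $\varphi_m$ for the maps induced by $t\mapsto at$ and $t\mapsto t^m$. Then
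$$[a]\varphi_m=\varphi_m[a^m],$$
and $[0]=0$ on $H_j(N(A))$ for $j>0$.

The following is Quillen's dilation trick [Q].

**Lemma 2.1.** *Let $B$ be a localization of a domain $A$. If $z\in H_j(N(A))$ vanishes in $H_j(N(B))$, then $[s]z=0$ for some $s\in A\cap B^\times$. If $z\in H_j(N(B))$, then $[s]z$ comes from $H_j(N(A))$ for some such $s$.*

*Proof.* The group $N(B)$ is the directed union of the groups $\ker(G(A[t/s])\to G(A))$. ∎

### Standard facts

Put $\pi=t^{-1}$ and $L(B)=G(B((\pi)))$. Fix a split maximal torus $T$, positive roots with highest root $\theta$, and root elements $e_\alpha(\cdot)$. In the apartment $\mathcal A=X_*(T)\otimes\mathbb R$, let
$$C=\{\nu:0\le\alpha(\nu)\le1\text{ for all }\alpha>0\}.$$

The affine Weyl group $W$ has simple reflections $s_i$, $i\in S=\{0,\dots,r\}$, where $s_0$ is the reflection in $\theta=1$. Write $\ell$ for its length function and $W_0=\langle s_1,\dots,s_r\rangle$. For $J\subsetneq S$, let $C_J$ be the face of $C$ fixed by $W_J$. It has dimension $r-|J|$.

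We use the following facts. For (F1) and (F4) see [PZ, §4.2], [RS, §4.2] and [Ha, §11]. For (F2) and (F3) see [BT] and [AB]. Fact (F5) is [So, §1.1].

**(F1)** For $J\subsetneq S$ there is a smooth affine parahoric group scheme $\mathcal G_J$ over $\mathbb Z[[\pi]]$ which equals $G$ after inverting $\pi$. Put $P_J(B)=\mathcal G_J(B[[\pi]])\subset L(B)$. For $K\subsetneq S$ there is a natural surjection $P_K(B)\to M_K(B)$, where $M_K$ is the split reductive $\mathbb Z$-group whose roots are the affine roots vanishing on $C_K$. For $J\subset K$, the group $P_J(B)$ is the preimage of the standard parabolic $Q_J(B)\subset M_K(B)$. For $K=\{1,\dots,r\}$ the surjection is $G(B[[\pi]])\to G(B)$.

Let $X(B)$ be the cell complex with one simplex $gC_J$ for each coset $gP_J(B)$ in $L(B)$, with the evident face relations. It has dimension $r$, and its top cells are called *chambers*. The pair $(L(B),X(B))$ is functorial for $\mathbb Z[[\pi]]$-algebra maps $B[[\pi]]\to B'[[\pi]]$, and in particular for ring maps $B\to B'$.

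**(F2)** For a field $F$, $X(F)$ is the Bruhat–Tits building, and is contractible. The stabilizer of $\nu\in\mathcal A$ is generated by $T(F[[\pi]])$ and the $e_\alpha(f)$ with $\deg_tf\le\alpha(\nu)$.

**(F3)** Let $P^-(F)\subset G(F[t])$ be the preimage of the negative Borel subgroup under $t\mapsto0$. Each chamber $c$ of $X(F)$ lies in the orbit $P^-(F)\,wC$ for a unique $w\in W$, its *position* $\operatorname{pos}(c)$. The coset $W_0\operatorname{pos}(c)$ is invariant under $G(F[t])$.

**(F4)** The big cell $B\mapsto N(B)\,G(B[[\pi]])$ is an open subfunctor of $L$. So $g\in L(B)$ lies in it if its reduction modulo every maximal ideal does.

**(F5)** For $\nu$ in the interior of $C_J$, let $\Pi_J\subset G$ be the parabolic with roots $\{\alpha:\alpha(\nu)\ge0\}$. Let $V_J$ be the vector group with roots $\{\alpha:\alpha(\nu)=1\}$. For a field $F$, the stabilizer of $C_J$ in $G(F[t])$ is $V_J(Ft)\rtimes\Pi_J(F)$.

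Here $V_J(Ft)$ denotes the elements whose root coordinates lie in $Ft$.

**Lemma 2.2.** *Let $B$ be a domain with fraction field $F$.*

1. *$X(B)$ is a subcomplex of $X(F)$ containing $\mathcal A$. The stabilizer of $C_J$ in $G(B[t])$ is $V_J(Bt)\rtimes\Pi_J(B)$.*
2. *If $B$ is a valuation ring, every chamber of $X(F)$ is $gC$ for some $g\in G(B[t,t^{-1}])$.*
3. *The endomorphisms $\varphi_m$, and $[a]$ for $a\in B^\times$, extend to maps of the pair $(N(B),X(B))$.*

*Proof.* (1) Since $\mathcal G_J$ is affine and $B((\pi))\cap F[[\pi]]=B[[\pi]]$, we have $P_J(B)=L(B)\cap P_J(F)$. The group $W$ has representatives in $L(\mathbb Z)$. The stabilizer is obtained by intersecting (F5) with $G(B[t])$.

(2) The chambers on a panel of $gC$ are the $g\,\iota(h)C$ with $h\in SL_2(F)$, where $\iota$ is the homomorphism attached to a simple affine root. They are parametrized by $\mathbb P^1(F)$, on which $SL_2(B)$ is transitive. Induct on the gallery distance from $C$.

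(3) For $\nu\in C$, send $g\nu$ to $\varphi_m(g)\cdot(m\nu)$, respectively to $([a]g)\cdot\nu$. These maps are well defined on $X(F)$ by (F2), and they preserve $X(B)$ by (1). ∎

**Definition.** A class in $H_j(N(A))$ is *tame* if it lifts to $X(A)$.

Ring maps preserve tameness. For a domain $A$, so do $\varphi_m$ and $[a]$ with $a\in A^\times$.

Finally, let $X^0(B)=G(B[t])\cdot C\subset X(B)$. If $B$ is a domain, Lemma 2.2(1) shows that $[b]$ acts on the pair $(N(B),X^0(B))$ for *every* $b\in B$.

## 3. General position

In this section $B$ is semilocal, and its residue fields $\kappa(\mathfrak m)$ at maximal ideals are infinite. The argument adapts the Solomon–Tits contraction and Abramenko's filtration of twin buildings [Ab].

We repeatedly use the following **approximation principle**. Let $Q$ be a standard parabolic subgroup of a split reductive $\mathbb Z$-group, possibly the whole group. Given nonempty open sets $O_{\mathfrak m}\subset Q_{\kappa(\mathfrak m)}$, some element of $Q(B)$ reduces into all of them. Indeed, the fibres of $Q$ are irreducible and $Q$ has an open subscheme $\mathbb A^a\times\mathbb G_m^b$, so the Chinese remainder theorem applies.

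**Lemma 3.1.** *Let $M$ be a split reductive $\mathbb Z$-group, with simple roots indexed by $K$ and standard parabolics $Q_J$. Let $\Omega_{\mathfrak m}\subset M_{\kappa(\mathfrak m)}$ be nonempty open sets, stable under right multiplication by $Q_\emptyset$. Call $g\in M(B)$ generic if it reduces into every $\Omega_{\mathfrak m}$.*

*Let $D$ be the augmented simplicial chain complex with basis the cosets $gQ_J(B)$, for $g$ generic and $J\subset K$, placed in degree $|K|-|J|-1$. Then $D$ is exact except in its top degree.*

*Proof.* Assume $K\ne\emptyset$. Let $U$ be the unipotent radical of $Q_\emptyset$, and $w_0$ the longest element of the Weyl group $W_K$. Represent elements of $W_K$ in $M(\mathbb Z)$. Consider a cycle below the top degree, supported on faces of $g_1Q_\emptyset,\dots,g_kQ_\emptyset$ with all $g_i$ generic.

We claim that there is $c\in M(B)$ such that, for all $i$,
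$$c^{-1}g_i\in u_iw_0Q_\emptyset(B)\text{ with }u_i\in U(B),\qquad cu_iv\text{ is generic for all }v\in W_K.$$
For fixed $i$, $v$ and $\mathfrak m$, this is an open condition on $c$. To see that it is nonempty, take $c=g_ibw_0^{-1}$ with $b\in Q_\emptyset$. Then $u_i=1$ and $cu_iv=g_ibw_0^{-1}v$. The closure of $Q_\emptyset w_0^{-1}vQ_\emptyset$ contains $1$, and $g_i\in\Omega_{\mathfrak m}$, so some $b$ works. Approximation proves the claim.

Let $\Sigma$ be the Coxeter complex of $W_K$. By the claim, $vW_J\mapsto cu_ivQ_J(B)$ defines a chain map $a_i$ from the augmented chains of $\Sigma$ to $D$. It sends $w_0W_J$ to $g_iQ_J(B)$.

For $J\neq\emptyset$, let $\Phi_J$ be the root subsystem spanned by $J$. Let $\Sigma_J\subset\Sigma$ be the subcomplex on which all positive roots in $w_0\Phi_J$ are nonnegative. It is a ball containing $w_0W_J$, and $\Sigma_{J'}\subset\Sigma_J$ when $J\subset J'$. By descending induction on $J$, choose chains $\eta_J$ in $\Sigma_J$ with
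$$\partial\eta_J=w_0W_J-\sum_{l\in K\setminus J}\pm\,\eta_{J\cup\{l\}},$$
using the signs of the simplicial boundary.

If $g_iQ_J(B)=g_{i'}Q_J(B)$, then $u_i^{-1}u_{i'}\in U\cap w_0Q_Jw_0^{-1}$. This group is the product of the root groups of the positive roots in $w_0\Phi_J$. Hence $a_i$ and $a_{i'}$ agree on $\Sigma_J$.

So $h(g_iQ_J(B))=a_i(\eta_J)$ is well defined for $J\ne\emptyset$, and $\partial h+h\partial=\mathrm{id}$ on these cells. The given cycle is therefore a boundary. ∎

**Lemma 3.2.** *Let $\sigma=gC_K$ be a cell of $X(\kappa)$, with $\kappa$ a field. The positions of the chambers containing $\sigma$ form one coset of $W_K$. Call its shortest element $\operatorname{pos}(\sigma)$. The $\mu\in M_K(\kappa)$ with $\operatorname{pos}(g\mu C)=\operatorname{pos}(\sigma)$ form a left translate of the big cell $U^-Q_\emptyset$ of $M_K$.*

*Proof.* By (F3), write $g=bwp$ with $b\in P^-(\kappa)$, $p\in P_K(\kappa)$ and $w$ shortest in $wW_K$. Then $w$ conjugates the negative root groups of $M_K$ into $P^-(\kappa)$. Hence $g\mu C$ has position $wv$ whenever $\bar p\mu\in U^-vQ_\emptyset$ with $v\in W_K$. ∎

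For a cell $\sigma$ of $X(B)$, let $\operatorname{pos}_{\mathfrak m}(\sigma)$ be the position of its reduction modulo $\mathfrak m$. Define its *height* to be $\sum_{\mathfrak m}\ell(\operatorname{pos}_{\mathfrak m}\sigma)$. The cells of height at most $n$ form an $N(B)$-stable subcomplex $X_{\le n}$.

**Proposition 3.3.** *We have $X_{\le0}\subset X^0(B)$. For $n>0$ and $j\ne r$, we have $H_j(X_{\le n},X_{\le n-1})=0$.*

*Proof.* By Lemma 3.2 and approximation, a cell of height zero is a face of a chamber $gC$ of height zero. By (F4),
$$g\in N(B)G(B[[\pi]])=G(B[t])P_\emptyset(B).$$
This proves the first assertion.

Now let $gC_J$ have height $n>0$ and positions $w_{\mathfrak m}$. Put
$$K=\{i\in S:\ell(w_{\mathfrak m}s_i)>\ell(w_{\mathfrak m})\text{ for all }\mathfrak m\}.$$
Then $J\subset K$. Also $K\ne S$, because some $w_{\mathfrak m}\ne1$. A face $gC_{J'}$ has height $n$ exactly when $J'\subset K$, and then it has the same positions $w_{\mathfrak m}$.

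Call $gC_K$ the *core* of $gC_J$. The relative chain complex is the direct sum, over all cores, of the subcomplexes spanned by the cells with a given core.

The cells with core $gC_K$ are those cells $g\mu C_J$, with $\mu\in M_K(B)$ and $J\subset K$, whose positions are the $w_{\mathfrak m}$. Let $\Omega_{\mathfrak m}$ be the open sets given by Lemma 3.2. The condition says that the reduction of $\mu Q_J$ meets $\Omega_{\mathfrak m}$ for every $\mathfrak m$. By approximation in $Q_J$, this holds exactly when $\mu Q_J(B)$ has a generic representative.

Each summand is thus a complex as in Lemma 3.1, shifted to have top degree $r$. ∎

**Corollary 3.4.** *Let $\Gamma\subset N(B)$ and $j<r$. If a class in $H_j(\Gamma)$ lifts to $X(B)$, then it lifts to $X^0(B)$.*

*Proof.* The pair $(X(B),X_{\le0})$ has no homology below degree $r$. It therefore has no $\Gamma$-equivariant homology below degree $r$. ∎

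## 4. Finite differences

Given elements $b_1,\dots,b_r$ of a ring and $I\subset\{1,\dots,r\}$, write $b_I=\sum_{i\in I}b_i$.

**Proposition 4.1.** *Let $B$ be a localization of a domain $A$, and let $j<r$.*

1. *Suppose $z\in H_j(N(A))$ lifts to $X^0(B)$. Then there is $s\in A\cap B^\times$ such that*
$$\sum_I(-1)^{|I|}[a+sb_I]\,z=0\qquad\text{for all }a,b_1,\dots,b_r\in A.$$
2. *For all $b_1,\dots,b_r\in B$, the operator $\sum_I(-1)^{|I|}[b_I]$ is zero on $H_j^{N(B)}(X^0(B))$.*

*Proof.* Take variables $x$ and $y=(y_1,\dots,y_r)$. Put $B'=B[x]$ and
$$\Gamma=\ker\Big(G\big(A[x]+(y)B'[y]\big)\to G(A)\Big),$$
the map being $x,y\mapsto0$. Let $Y$ be the complex whose cells of type $J$ are the cosets in $G(B'[y])$ of
$$V_J(B'y_1+\dots+B'y_r)\rtimes\Pi_J(B').$$
These are groups by Lemma 2.2(1) for $B'$, and they increase with $J$.

By the same lemma, the substitution $t\mapsto x+y_I$ defines a map of pairs
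$$\iota_I:(N(A),X^0(B))\to(\Gamma,Y).$$
We claim that
$$\sum_I(-1)^{|I|}\iota_{I*}=0\quad\text{on }H_j^{N(A)}(X^0(B)).\tag{4.1}$$

The substitutions $y_i\mapsto0$ give commuting idempotent endomorphisms $p_i$ of $(\Gamma,Y)$. Put $\epsilon=\prod_i(1-p_{i*})$. The sum in (4.1) equals $\pm\epsilon\,\iota_{\{1,\dots,r\}*}$. So it suffices to show that $\epsilon=0$ on $H_j^\Gamma(Y)$.

Every $\Gamma$-orbit of cells has a representative given by some $g\in G(B')$. Such a cell is fixed by all the $p_i$. Its stabilizer is $(Z_1\times\dots\times Z_r)\rtimes H$, where
$$Z_i=gV_J(B'y_i)g^{-1},\qquad H=\Gamma\cap g\Pi_J(B')g^{-1}.$$
The group $H$ normalizes each $Z_i$. The map $p_i$ kills $Z_i$ and fixes $H$ and the other factors.

The image of $\epsilon$ on $H_q(Z_1\times\dots\times Z_r)$ is $\tilde H_q(BZ_1\wedge\dots\wedge BZ_r)$, which vanishes for $q<r$. Taking the image of an idempotent is exact. The Hochschild–Serre spectral sequence therefore shows that $\epsilon$ kills the homology of each stabilizer below degree $r$. The isotropy spectral sequence then shows that $\epsilon$ kills $H_j^\Gamma(Y)$. This proves (4.1).

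For (2), take $A=B$ and substitute $x\mapsto0$, $y_i\mapsto b_it$.

For (1), equation (4.1) gives $\sum_I(-1)^{|I|}\iota_{I*}z=0$ in $H_j(\Gamma)$. The ring $A[x]+(y)B'[y]$ is the directed union of the polynomial rings $A[x,y_1/s,\dots,y_r/s]$. So the relation already holds in the homology of $\ker(G(A[x,y/s])\to G(A))$ for some $s$. Substitute $x\mapsto at$ and $y_i/s\mapsto b_it$. ∎

## 5. Vanishing of tame classes

Put $m_0=(2^r-1)!$.

**Theorem 5.1.** *Let $A$ be a domain whose residue fields at maximal ideals are infinite. If $0<j<r$ and $z\in H_j(N(A))$ is tame, then $\varphi_{m_0}z=0$.*

Step 1 below uses a power-sum argument in the style of Nesterenko–Suslin [NS]. Step 3 uses the idea of factoring multiplicative polynomial maps into ring homomorphisms; compare [DTV].

*Proof.* **Step 1: the semilocal case.** Suppose $A=B$ is semilocal. Choose $b_1,\dots,b_r\in B$ such that $b_I$ is a unit for every $I\ne\emptyset$. In the group ring $\mathbb Z[B^\times]$ put
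$$\sigma_m=\sum_{I\ne\emptyset}(-1)^{|I|}[b_I]^m\qquad(m\ge0).$$

For $a\in B^\times$ and $m\ge1$, the class $\varphi_m[a]z$ is tame. Corollary 3.4 and Proposition 4.1(2) give
$$0=\sigma_1\varphi_m[a]z=\varphi_m\sigma_m[a]z.$$
If $m\le2^r-1$, then $\varphi_{m_0}=\varphi_{m_0/m}\varphi_m$. Hence $\varphi_{m_0}(\gamma z)=0$ for every $\gamma$ in the ideal $(\sigma_1,\dots,\sigma_{2^r-1})$.

This is the unit ideal. To see it, write
$$q(Z)=\prod_{I\neq\emptyset}(Z-[b_I])=\sum_mc_mZ^m.$$
Then
$$\sum_mc_m\sigma_m=\sum_{I\neq\emptyset}(-1)^{|I|}q([b_I])=0,$$
and both $c_0$ and $\sigma_0=-1$ are units. Thus $\varphi_{m_0}z=0$.

**Step 2: polynomiality.** Now let $A$ be general. The class $z'=\varphi_{m_0}z$ is tame. Consider the function $f(a)=[a]z'$ on $A$.

The group ring of $(A,+)$ acts on functions by translation. Let $\Delta_b$ be the difference operator $(\Delta_bf)(a)=f(a+b)-f(a)$. For an ideal $\mathfrak a\subset A$, let $\Delta(\mathfrak a)$ be the ideal of the group ring generated by the $\Delta_b$ with $b\in\mathfrak a$. Since $\Delta_{b+b'}=\Delta_b+\Delta_{b'}+\Delta_b\Delta_{b'}$, we have
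$$\Delta(\mathfrak a+\mathfrak a')=\Delta(\mathfrak a)+\Delta(\mathfrak a').$$

Let $\mathfrak m$ be a maximal ideal. By Corollary 3.4 with $\Gamma=N(A)$, the class $z'$ lifts to $X^0(A_{\mathfrak m})$. Proposition 4.1(1) gives $s\notin\mathfrak m$ with $\Delta(sA)^rf=0$.

Finitely many of these elements $s$, say $k$ of them, generate the unit ideal. Hence $\Delta(A)^{kr}f=0$. That is, all $kr$-fold differences of $f$ vanish.

**Step 3: from semilocal to global.** Suppose $z'\ne0$. The group $H_j(N(A))$ is a module over the monoid ring of $(A,\cdot)$. Choose a maximal ideal of this monoid ring containing the annihilator of $z'$, and let $\Bbbk$ be its residue field.

We obtain a multiplicative map $\chi:A\to\Bbbk$ with $\chi(1)=1$, such that
$$[s]z'=0\ \Longrightarrow\ \chi(s)=0.\tag{5.1}$$
In particular $\chi(0)=0$. By Step 2, all sufficiently high differences of $\chi$ vanish.

Let $d\ge1$ be the largest order of a nonzero difference of $\chi$. The $d$-fold differences are constant functions. Therefore
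$$\delta(a_1,\dots,a_d)=(\Delta_{a_1}\cdots\Delta_{a_d}\chi)(0)$$
is nonzero and additive in each variable. Multiplicativity of $\chi$ gives
$$\delta(aa_1,\dots,aa_d)=\chi(a)\,\delta(a_1,\dots,a_d).$$

So $\delta$ is a nonzero $\Bbbk$-linear functional on the ring $A^{\otimes d}\otimes\Bbbk$, with tensor products over $\mathbb Z$. It vanishes on the ideal generated by all $a^{\otimes d}\otimes1-1\otimes\chi(a)$. This ideal therefore lies in a prime ideal $\mathfrak P$. Let $\mathfrak p_1,\dots,\mathfrak p_d$ be the contractions of $\mathfrak P$ to the $d$ copies of $A$. Then
$$s\notin\mathfrak p_1\cup\dots\cup\mathfrak p_d\ \Longrightarrow\ \chi(s)\ne0.\tag{5.2}$$

Choose maximal ideals $\mathfrak m_i\supset\mathfrak p_i$, and let $B$ be the semilocalization of $A$ at them. By Step 1, $z'$ vanishes over $B$. By Lemma 2.1, $[s]z'=0$ for some $s$ outside all the $\mathfrak m_i$. This contradicts (5.1) and (5.2). ∎

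## 6. Polynomial rings

In §§6–7, $\Lambda$ is a valuation ring with maximal ideal $\mathfrak n$ and infinite residue field. It may be a field.

**Theorem 6.1.** *Let $A=\Lambda[x_1,\dots,x_n]$. Then $\varphi_{m_0}$ is zero on $H_j(N(A))$ for $0<j<r$.*

*Proof.* Let $z\in H_j(N(A))$. Take variables $u=(u_1,\dots,u_n)$, and embed $A[t]$ in $\Lambda[u][t]$ by $x_i\mapsto u_it$.

The localization of $\Lambda[u]$ at $\mathfrak n\Lambda[u]$ is the valuation ring of the Gauss valuation. Let $F$ be its fraction field. By Lemma 2.2, the contractible complex $X(F)$ is the directed union of the subcomplexes $X(\Lambda[u]_h)$ with $h\notin\mathfrak n\Lambda[u]$. Each is stable under $N(A)$. So $z$ lifts to one of them.

Choose $c\in\Lambda^n$ with $h(c)\in\Lambda^\times$. Then $u_i\mapsto c_i+x_i\pi$ defines a continuous $\mathbb Z[[\pi]]$-algebra map
$$\Lambda[u]_h[[\pi]]\to A[[\pi]].$$
It induces $X(\Lambda[u]_h)\to X(A)$. This map is equivariant for the automorphism $\tau_1$ of $N(A)$, where $\tau_m$ denotes the substitution $x_i\mapsto x_i+c_it^m$. Hence $\tau_1z$ is tame.

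All residue fields of $A$ are infinite, so Theorem 5.1 gives
$$\tau_{m_0}\varphi_{m_0}z=\varphi_{m_0}\tau_1z=0.$$
Since $\tau_{m_0}$ is an automorphism, $\varphi_{m_0}z=0$. ∎

## 7. Smooth algebras

Put $A[t^{1/\infty}]=\bigcup_mA[t^{1/m}]$, and
$$N_\infty(A)=\ker\big(G(A[t^{1/\infty}])\to G(A)\big).$$
This is the colimit of copies of $N(A)$ along the maps $\varphi_m$.

Call $A$ *good* if $\tilde H_j(N_\infty(A[x_1,\dots,x_n]))=0$ for all $j<r$ and all $n$. Good rings are closed under retracts, filtered colimits and adjoining variables. By Theorem 6.1, $\Lambda$ is good.

We need one further known result, the Bass–Quillen theorem for torsors.

**(BQ)** *If $A$ is smooth over $\Lambda$, every Nisnevich-locally trivial $G$-torsor over $A[t]$ is extended from $A$.*

For infinite fields this is due to Asok–Hoyois–Wendt [AHW, §3.3], extending Lindel's theorem for vector bundles. For valuation rings it is the main theorem of Guo–Liu [GL].

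For $f\in A$, define
$$A_q=A[u_0,\dots,u_q]/(u_0+\dots+u_q-f)\cong A[u_1,\dots,u_q].$$
These rings form a simplicial ring $A_\bullet$, augmented to $A/f$. The faces are $u_i\mapsto0$ and the degeneracies are $u_i\mapsto u_i+u_{i+1}$, with the usual reindexing. For $f=1$ this is the standard simplicial ring $A[\Delta^\bullet]$.

The next proof is modelled on the localization theorem of Morel–Voevodsky [MV].

**Proposition 7.1.** *Let $f\in A$ be a nonzerodivisor, and suppose $A$ and $\bar A=A/f$ are smooth over $\Lambda$. Then $N(A_\bullet)\to N(\bar A)$ is a weak equivalence of simplicial groups.*

*Proof.* (i) *The case $A=\bar A[f]$, with $f$ a variable.* Here $A_q=\bar A[u_0,\dots,u_q]$. The maps $u_i\mapsto u_{i+1}$ form an extra degeneracy, which proves the assertion.

(ii) *The simplicial group $N(A_\bullet[1/f])$ is contractible.* Rescaling the $u_i$ by $f$ identifies $A_\bullet[1/f]$ with $A_f[\Delta^\bullet]$. On $N(A_f[\Delta^q])$, the substitutions $t\mapsto(u_k+\dots+u_q)t$ for $0\le k\le q+1$ define a simplicial homotopy between the identity and the trivial map.

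(iii) *If $A\to A'$ is étale and $A/f\cong A'/f$, then $N(A_\bullet)\to N(A'_\bullet)$ is a weak equivalence.* For each $q$, the rings $A_q$, $A'_q$, $A_q[1/f]$, $A'_q[1/f]$ form an elementary Nisnevich square. We claim that
$$N(A_q[1/f])/N(A_q)\longrightarrow N(A'_q[1/f])/N(A'_q)\tag{7.1}$$
is bijective. It is injective because $N$ is a Nisnevich sheaf.

For surjectivity, let $g\in N(A'_q[1/f])$. Gluing trivial torsors along $g$ gives a $G$-torsor over $A_q[t]$ which is trivial at $t=0$. By (BQ) it is trivial. So $g=g_1g_2$ with $g_1\in G(A_q[1/f][t])$ and $g_2\in G(A'_q[t])$. Since $g_1(0)g_2(0)=1$, we have
$$g=\big(g_1\,g_1(0)^{-1}\big)\big(g_2(0)^{-1}g_2\big),$$
and both factors are trivial at $t=0$. This proves the claim.

By (ii), the two sides of (7.1), as $q$ varies, are the bases of principal fibrations with contractible total spaces. Their fibres are $N(A_\bullet)$ and $N(A'_\bullet)$, so (iii) follows.

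(iv) *The general case.* Since $\bar A$ is smooth, there is an étale map $A\to A'$ with $A'/f=\bar A$, together with a $\Lambda$-algebra section $\bar A\to A'$. This is [SP, Tag 07M7], applied to $A\otimes_\Lambda\bar A\to\bar A$.

Consider the map of smooth $\Lambda$-algebras $\bar A[Z]\to A'$ with $Z\mapsto f$. By the conormal sequence it induces an isomorphism on differentials along $f=0$, so it is étale there. After inverting an element of $1+fA'$, it is étale everywhere. Now apply (iii) to both maps $A\to A'\leftarrow\bar A[Z]$, and use (i). ∎

**Theorem 7.2.** *Smooth $\Lambda$-algebras are good. So are regular rings containing an infinite field.*

*Proof.* In the situation of Proposition 7.1, pass to the colimit along the $\varphi_m$. This gives a spectral sequence
$$E^1_{p,q}=H_q(N_\infty(A_p))\Longrightarrow H_{p+q}(N_\infty(\bar A)).$$
If $A$ is good, the rows $0<q<r$ vanish, and the row $q=0$ is the constant simplicial group $\mathbb Z$. The same applies after adjoining variables. So $\bar A$ is good whenever $A$ is.

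Every smooth $\Lambda$-algebra is a retract of a standard smooth one [SP, Tag 07CH]. The latter has the form $\Lambda[x]_g/(f_1,\dots,f_c)$, where $g$ is a $c\times c$ Jacobian minor of the $f_i$. Starting from $\Lambda[x,w]$, divide successively by
$$gw-1,\ f_1,\ \dots,\ f_c.$$
The map $(f_1,\dots,f_c):\operatorname{Spec}\Lambda[x]_g\to\mathbb A^c_\Lambda$ is smooth. So at each stage we divide by a nonzerodivisor and obtain a smooth algebra. This proves the first assertion.

Now let $R$ be regular and contain an infinite field $k$, with prime field $k_0$. By Popescu's theorem [Po], $R$ is a filtered colimit of smooth $k_0$-algebras. Hence $R\otimes_{k_0}k$ is a filtered colimit of smooth $k$-algebras, and is good. The ring $R$ is a retract of it. ∎

**Proof of Theorem A.** It suffices to treat one variable. Put $R'=R[t]$ and $R''=R'[y^{1/\infty}]$. Let $\mathcal H$ be one of the functors in the theorem, taking $G=SL_{r+1}$ when $\mathcal H=GL_{r+1}$. We may assume $r\ge2$. Then
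$$\mathcal H(R'')=N_\infty(R')\rtimes\mathcal H(R').$$
For $GL_{r+1}$ this holds because $R'$ is reduced. For $E$ it follows from the degree 1 result quoted in §1.

By Theorem 7.2 and the Hochschild–Serre spectral sequence, the inclusion $\mathcal H(R')\to\mathcal H(R'')$ is an isomorphism on $H_j$ for $j<r$. The two ring maps $R''\to R'$ sending all $y^{1/m}$ to $0$, respectively to $1$, are both left inverse to the inclusion. So they agree on $H_j$.

Precompose them with the $R$-algebra map $R'\to R''$ given by $t\mapsto ty$. We find that $t\mapsto0$ induces the identity of $H_j(\mathcal H(R[t]))$. The split injection $H_j(\mathcal H(R))\to H_j(\mathcal H(R[t]))$ is therefore onto. ∎

**Proof of Corollary C.** By the degree 1 result, $E(R[\Delta^\bullet])$ is the identity component of $G(R[\Delta^\bullet])$. Its classifying space is simply connected, so we obtain a map
$$BE(R)^+\to BE(R[\Delta^\bullet]).$$
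In the spectral sequence $H_q(E(R[\Delta^p]))\Rightarrow H_{p+q}(BE(R[\Delta^\bullet]))$, the rows $q<r$ are constant by Theorem A. So the map is bijective on $H_j$ for $j<r$ and surjective on $H_r$. By the relative Hurewicz theorem, the same holds for homotopy groups.

Finally, $\pi_{j-1}G(R[\Delta^\bullet])=[S^{j-1}\wedge(\operatorname{Spec}R)_+,G]_{\mathbb A^1,*}$ by (BQ) and [AHW, §§2.1 and 2.4]. ∎

## 8. Failure in degree $r$

We now prove Theorem B. The idea is to compare the position of a chamber at a closed point with its position at the generic point.

### The cocycle

Let $B$ be a local domain with residue field $\kappa$ and fraction field $F$. Let $\mathcal F$ be the free abelian group on $(W_0\backslash W)^2$. For a chamber $c$ of $X(F)$, put
$$\omega(c)=\big(W_0\operatorname{pos}_\kappa c,\ W_0\operatorname{pos}_Fc\big)\in\mathcal F$$
if $c\in X(B)$ and $\operatorname{pos}_\kappa c\notin W_0$. Put $\omega(c)=0$ otherwise.

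Orient chambers by their types. Since $\dim X(F)=r$, the cochain $\omega$ is a cocycle. It is invariant under $G(B[t])$ and under $[a]$ for $a\in B^\times$, and it vanishes on $X^0(B)$. It therefore defines homomorphisms $\omega_*$ to $\mathcal F$ from both
$$H_r(G(B[t]))\qquad\text{and}\qquad H_r^{N(B)}(X(B),X^0(B)).$$
They agree on classes coming from $H_r^{N(B)}(X(B))$.

Let $\mathfrak p\ne0$ be a prime of $R$ with infinite residue field, and take $B=R_{\mathfrak p}$. We show that $\omega_*H_r(N(R))$ has infinite rank. This proves Theorem B for $R$, because classes from $N(R)$ die in $H_r(G(R))$ and subgroups of $\mathcal F$ are free. It also proves the statement about $E$, since in that case $N(R)\subset E(R[t])$.

### Relative cycles

Choose $0\ne\varpi\in\mathfrak p$. Let $\lambda$ be a strictly dominant element of the coroot lattice, and put $k=\theta(\lambda)\ge2$. Let $w\in W$ be translation by $\lambda$.

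Then $w$ is the shortest element of $W_0w$. The only wall of $wC=\lambda+C$ that does not separate it from $C$ is the wall $\theta=k+1$, which has type $0$. So $\ell(ws_i)>\ell(w)$ only for $i=0$.

Consider the chamber
$$c=e_{-\theta}(\varpi t^{-k})\,wC\in X(B).$$
Clearly $\operatorname{pos}_\kappa c=w$. Over $F$ we have
$$e_{-\theta}(\varpi t^{-k})=e_\theta(\varpi^{-1}t^k)\,\dot\rho\,e_\theta(\varpi^{-1}t^k),$$
where $\dot\rho$ represents the reflection $\rho$ in the wall $\theta=k$. The element $e_\theta(\varpi^{-1}t^k)$ fixes $wC$ and lies in $N(F)$. Hence $\operatorname{pos}_Fc=\rho w$.

The wall of type $0$ of $\rho wC$ is $\theta=k-1$, which separates $\rho wC$ from $C$. By Lemma 3.2, every other chamber on the type $0$ panel of $c$ has position $\rho ws_0$ over $F$. Also $W_0\rho ws_0\ne W_0\rho w$, because the wall $\theta=k-1$ does not contain the origin.

Over $\kappa$, all but one of the chambers on this panel have position $w$. So we can choose a chamber $c'\ne c$ of $X(B)$ on the panel with $\operatorname{pos}_\kappa c'=w$.

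Put $n=\ell(w)$. The common panel cancels in $\partial(c-c')$, and the other panels have height $<n$. By Proposition 3.3, $H_{r-1}(X_{\le n-1},X_{\le0})=0$. So there is a cycle of the pair $(X(B),X^0(B))$ of the form
$$\xi_\lambda=c-c'+(\text{chambers of height}<n).$$

The part of $\omega(\xi_\lambda)$ with first coordinate $W_0w$ is
$$(W_0w,W_0\rho w)-(W_0w,W_0\rho ws_0)\ne0.$$
In every other term, the first coordinate has a representative of length $<n$. Choosing $\lambda$ with increasing lengths therefore gives infinitely many linearly independent values $\omega(\xi_\lambda)$.

### Absolute classes

Choose $b_1,\dots,b_r\in B$ with $b_I$ a unit for all $I\ne\emptyset$, and put
$$\Theta=-\sum_{I\ne\emptyset}(-1)^{|I|}[b_I].$$
The coefficients sum to $1$, so $\omega_*\Theta=\omega_*$. Regard $\xi_\lambda$ as an $N(B)$-equivariant relative class. By Proposition 4.1(2),
$$\partial\Theta\xi_\lambda=[0]\,\partial\xi_\lambda\quad\text{in }H_{r-1}^{N(B)}(X^0(B)).$$

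The map $[0]$ factors through the ordinary homology of $G(B)\cdot C$. This space is contractible, by the homotopy $g\nu\mapsto g(\varepsilon\nu)$ for $0\le\varepsilon\le1$. Hence $[0]\partial\xi_\lambda=0$; for $r=1$ we use that $\partial\xi_\lambda$ has augmentation zero.

So $\Theta\xi_\lambda$ lifts to $H_r^{N(B)}(X(B))$. The image $z_\lambda\in H_r(N(B))$ of a lift satisfies $\omega_*z_\lambda=\omega(\xi_\lambda)$. By Lemma 2.1, some $[s]z_\lambda$ with $s\in B^\times$ comes from $H_r(N(R))$, and it has the same value under $\omega_*$. Thus $\omega_*H_r(N(R))$ has infinite rank.

### The ring $\mathbb Z$

Apply the above to $\mathbb Z[x]$ and $\mathfrak p=(x)$. Given $q$, choose $z_1,\dots,z_q\in H_r(N(\mathbb Z[x]))$ with linearly independent values under $\omega_*$.

The ring $\mathbb Z[x]_{(x)}$ is a discrete valuation ring. By Lemma 2.2(2), the $z_i$ lift to $X(\mathbb Z[x]_h)$ for some $h$ with $h(0)\ne0$. Each lift determines a finite sum of chambers, modulo the action of $N(\mathbb Z[x])$, and $\omega_*z_i$ is the value of $\omega$ on this sum.

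For a prime $p\nmid h(0)$, specialize along $\mathbb Z[x]_h\to\mathbb Z_{(p)}$, $x\mapsto p$. We check that for all but finitely many $p$ this preserves both positions of each of the finitely many chambers $gC$ involved.

The position $v$ over $\mathbb Q(x)$ is witnessed by an equation $g=bvb'$ with $b\in P^-(\mathbb Q(x))$ and $b'\in P_\emptyset(\mathbb Q(x))$. The element $b$ is polynomial in $t$, so it is defined over $\mathbb Z[x]_{hh'}$ for some $h'\ne0$. By Lemma 2.2(1), $b'\in P_\emptyset(\mathbb Z[x]_{hh'})$. So the equation specializes to $\mathbb Q$ whenever $h'(p)\ne0$.

In the same way, the equation witnessing the position at $x=0$ holds over some $\mathbb Z[1/d]$. It reduces modulo every prime $p\nmid d$. Setting $x=0$ and reducing modulo $p$ is the same as setting $x=p$ and reducing modulo $p$.

Hence, for large $p$, the images of $z_1,\dots,z_q$ in $H_r(N(\mathbb Z))$ take the same independent values under the cocycle $\omega$ attached to $\mathbb Z_{(p)}$. Since $q$ was arbitrary, the kernel $\mathcal K$ of $H_r(G(\mathbb Z[t]))\to H_r(G(\mathbb Z))$ has free abelian quotients of every finite rank.

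It remains to find a free quotient of infinite rank. Let $\mathcal K'$ be the quotient of $\mathcal K$ by the common kernel of all homomorphisms $\mathcal K\to\mathbb Z$. It is countable, has infinite rank, and embeds in a countable product of copies of $\mathbb Z$. By the Baer–Specker theorem [Sp], countable subgroups of such a product are free. This completes the proof of Theorem B. ∎
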